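# Springer sheaves and graded Hecke algebras for noncrystallographic and complex reflection groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Springer theory attaches perverse sheaves to a Weyl group by means of a reductive group. We construct such sheaves from the reflection group $W\subseteq GL(V)$ alone, whenever its parabolic subgroups of rank at most two are real. This covers all irreducible finite Coxeter groups, the groups $G(r,r,n)$, and $G_{24},G_{27},G_{29},G_{33},G_{34}$. The sheaves live on a space of curves in $V/W$. We bound their singular support, prove that Drinfeld's graded Hecke algebra for $V\oplus V^*$ acts on them, and obtain a geometric Springer correspondence for each of these groups.

## 0. Introduction

A recurring aim in the study of complex reflection groups is to recover the geometry that a reductive group provides for its Weyl group. Ram and Shepler [RS] classified Drinfeld's graded Hecke algebras [Dr] for reflection groups $W\subseteq GL(V)$ with one such goal in view, a Springer correspondence. They found that many nonreal groups, among them $G_{27},G_{29},G_{33},G_{34}$, have only the trivial algebra. On $V\oplus V^*$, Drinfeld's construction always gives a nontrivial algebra, the rational Cherednik algebra [EG]. What has been missing is a Springer sheaf for it to act on.

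In the absence of a reductive group, Springer correspondences have been modelled by tempered modules [KR] and by the Lusztig–Shoji algorithm [AA]. Shoji [Sh] obtained a geometric correspondence for $G(r,1,n)$ from varieties attached to classical groups. We know of no earlier geometric construction for $H_3$, $H_4$ or the five exceptional groups listed below.

Our starting point comes from the Hitchin fibration. For a Weyl group, the support theorems of Ngô [Ng] and Yun [Yu2] express the stable cohomology of parabolic Hitchin fibres through intersection complexes of exterior powers of one local system. Yun [Yu1] and Oblomkov–Yun [OY] use the fibration to construct actions of Cherednik algebras. The fibration needs a root datum, but the local system needs only $W$ and $V$. We therefore take these intersection complexes as a definition.

Call $W$ *locally real* if its parabolic subgroups of rank at most two are real reflection groups. By the classification (see [OT, Ch. 6, App. C]), the irreducible ones are
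$$\text{the Coxeter groups},\qquad G(r,r,n),\qquad G_{24},\ G_{27},\ G_{29},\ G_{33},\ G_{34}.$$
For all of these groups, by one argument, we

1. prove that the singular support of the intersection complexes consists of limits of conormal vectors to loci of nodal curves (Theorem 2.8),
2. construct an action on them of Drinfeld's graded Hecke algebra for $V\oplus V^*$ (Theorem 3.5), and
3. construct a Springer correspondence, that is, an injection from the irreducible representations of $W$ to pairs consisting of a stratum of a nilpotent locus and an irreducible local system (Theorem 4.2).

The strata in (3) are indexed by conjugacy classes of $W$. For Weyl groups, they are the strata to which the Kazhdan–Lusztig map [KL] relates nilpotent orbits; see also [BKV].

When a Hitchin fibration exists, bounds like (1) are deduced from the smoothness of its total space [MS]. Here there is no total space. We use instead a microlocal form of Hartogs' theorem, an elementary case of the extension principles in [KV]. It reduces (1) to dihedral groups and (2) to the group of order two.

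Our results have the following limits. They do not treat reflections of order greater than two, and (1) fails for $G(4,2,2)$ (Section 5C). The construction uses an auxiliary large integer $e$, and we do not compare different values of $e$. We determine which representation belongs to the smallest stratum, but we do not compute the full correspondence or compare it with the classical one.

## 1. Cameral covers

In this section, we define the sheaves and list the degenerations that must be examined directly.

Let $W\subseteq GL(V)$ be irreducible and locally real, of rank $n$. Its reflections have order two. Let $N$ be their number, and write $sv=v-\langle v,\alpha_s^\vee\rangle\alpha_s$. Let $f\colon V\to\mathbb C^n$ be given by basic invariants of degrees $d_1,\dots,d_n$. Define $\Delta$ by $\Delta\circ f=\prod_s(\alpha_s^\vee)^2$, which is a constant multiple of $(\det df)^2$.

Fix $e\ge 2N+2$ and put $E=\bigoplus_j\mathcal O(ed_j)$ on $\mathbb P^1$. Let $a\in H^0(E)$ with $\Delta(a)\neq0$. Away from the zeros of $\Delta(a)$, the solutions $\gamma\in V\otimes\mathcal O(e)$ of $f(\gamma)=a$ form a principal $W$-cover, the *cameral cover*. Let $\mathcal F_a$ be the associated local system with fibre $V$, extended to $\mathbb P^1$ by ordinary direct image. Set
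$$\mathcal A=\{a\in H^0(E)\mid \Delta(a)\ne0,\ H^0(\mathbb P^1,\mathcal F_a)=0\}.$$
If $H^0(\mathcal F_a)\neq 0$, the monodromy lies in a proper parabolic subgroup, and $a$ is in the image of a smaller space of sections under a finite map. So $\mathcal A$ is open and dense. Put
$$\widetilde{\mathcal A}=\{(a,x)\in\mathcal A\times V\mid f(x)=a(0)\},\qquad \mathcal N=\{a\in\mathcal A\mid a(0)=0\}.$$
The variety $\widetilde{\mathcal A}$ is smooth, and the projection $\sigma\colon\widetilde{\mathcal A}\to\mathcal A$ is the quotient by $W$. We identify the *nilpotent locus* $\mathcal N$ with the submanifold $x=0$.

Let $\mathcal U\subseteq\mathcal A$ be the set where the zeros of $\Delta(a)$ are simple and different from $0$. The spaces $H^1(\mathbb P^1,\mathcal F_a)$ form a local system $\mathcal R$ on $\mathcal U$. Write $IC$ for the perverse middle extension of a local system, semisimple or not. Define
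$$M_i=IC\big(\sigma^*\textstyle\bigwedge^i\mathcal R\big),\qquad P_i=\sigma_*M_i,\qquad M=\bigoplus_iM_i,\qquad P=\bigoplus_iP_i.\tag{1.1}$$
The group $W$ acts on each $P_i$.

Near $p\in\mathbb P^1$, choose a coordinate $t$ centred at $p$ and trivialize $\mathcal O(e)$. Then $a=f(\gamma)$ for a Puiseux series $\gamma$, with monodromy $w_p\in W$. Let $k_p$ be the order of $\Delta(a)$ at $p$. Let $W_p$ be the stabilizer of $\gamma(p)$, and $\rho_p$ its rank. Let $\gamma^\perp$ be the component of $\gamma$ in $(V^{W_p})^\perp$. The *leading part* $\bar\gamma$ is the sum of the terms of $\gamma^\perp$ with exponents in $(0,1]$. It lies in a vector space of dimension $\rho_p$.

Let $\mathcal V_p$ be the space of formal $V$-valued Puiseux series with monodromy $w_p$, and $\mathcal V_p^{>m}$ the subspace of series of order greater than $m$. We identify $\mathcal V_p$ with $\mathbb C((t))^n$ by $df_\gamma$. Then $\mathcal V_p^{>-1}\subseteq\mathbb C[[t]]^n$. If the eigenvalues of $w_p$ are $\exp(2\pi i\theta_j)$ with $0<\theta_j\le1$, taking a determinant shows that the codimension is
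$$\delta_p=\tfrac12k_p-\sum_j(1-\theta_j).\tag{1.2}$$
If $\rho_p\le2$, then $W_p$ is real, so $2\delta_p=k_p-\operatorname{codim}V^{w_p}$. Put $\delta(a)=\sum_p\delta_p$.

A *node* of $a$ is a point $p\ne0$ with $k_p=2$ and $\rho_p=1$. A zero of $\Delta(a)$ is *bad* if it equals $0$, or if it is multiple and not a node. We call $a$ *nodal* if it has no bad points.

**Lemma 1.3.** *If $D=\sum m_pp$ is effective and $\deg D\le e+1$, then $H^0(E)\to\bigoplus_p\mathbb C[[t]]^n/\mathcal V_p^{>m_p-1}$ is surjective.*

*Proof.* By Serre duality, a functional vanishing on the image is given by a rational section $\varphi$ of $E^*\otimes\Omega^1$. On the normalized cameral cover, $\varphi\circ df_\gamma$ is a holomorphic section of the pullback of $V^*\otimes\Omega^1(D)\otimes\mathcal O(-e)$. The line bundle has negative degree, so $\varphi=0$. ∎

The next lemma is a variant of the codimension count in [GKM2].

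**Lemma 1.4.** *Let $a$ be a general point of an irreducible subvariety or analytic germ $Z\subseteq\mathcal A$, and put $r(Z)=\operatorname{codim}Z-\delta(a)$.*

(a) *We have $r(Z)\ge0$. If $r(Z)=0$, then $a$ is nodal.*

(b) *If $r(Z)=1$ and $a$ is not nodal, then $a$ has exactly one bad point $p$, of one of these types:*

- I. $p=0$, $\rho_p=1$, $k_p\le2$;
- II. $p\neq0$, $\rho_p=1$, $k_p\in\{3,4\}$;
- III. $p\neq0$, $\rho_p=2$, $w_p\neq1$, *and $\bar\gamma$ is general;*
- IV. $p\ne0$, $\rho_p=2$, $w_p=1$, *and $\bar\gamma$ is general.*

(c) *If $Z\subseteq\mathcal N$, then $r(Z)\ge n$. If equality holds, then $\bar\gamma$ is general at $0$ and there is no other bad point.*

*Proof.* Near $a$ in $Z$, the zeros $p$ move holomorphically with constant $k_p,w_p,W_p$, and the series $\gamma$ vary holomorphically. A tangent vector to $Z$ therefore has germ $\dot\gamma-\dot p\,\partial_t\gamma$ at $p$, where $\dot\gamma$ has order $\geq 0$ and $\dot\gamma^\perp$ has positive order. So $T_aZ$ lies in the space $I$ of sections belonging to every $\mathcal V_p^{>-1}$. By Lemma 1.3, $I$ has codimension $\delta(a)$.

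Let $\mathcal Q_p$ be the $(V^{W_p})^\perp$-component of $\mathcal V_p^{>-1}/\mathcal V_p^{>1}$. It has dimension $2\rho_p$. Let $r_p$ be the codimension of the image of $T_aZ$ in $\mathcal Q_p$. For $p\neq q$, the map $I\to\mathcal Q_p\oplus\mathcal Q_q$ is onto by Lemma 1.3, so $r(Z)\ge r_p+r_q$.

Let $c_p$ be the dimension of the cokernel of $d\bar\gamma$ on $T_aZ$. The form of the tangent vectors gives
$$r_p\ge\rho_p-1+c_p.$$
If $p=0$, then $\dot p=0$ and $r_0\ge\rho_0+c_0$. If $\rho_p=1$ and $k_p\ge3$, then $\bar\gamma=0$ and $c_p=1$. If moreover $k_p\ge5$, then $\partial_t\gamma^\perp$ has order greater than $1$, and $r_p=2$. Finally, $c_p=0$ means that $\bar\gamma$ fills out an open set. All three statements follow. ∎

**Lemma 1.5.** *Let $a\in\mathcal A$, and choose small disjoint discs $D_p$ about the multiple zeros of $\Delta(a)$.*

(a) *Near $a$, we have $\mathcal R=\mathcal R'\oplus\bigoplus_p\mathcal R_p$. Here $\mathcal R'$ is constant, $\mathcal R_p$ has rank $k_p-\operatorname{codim}V^{w_p}$, and motions of zeros outside $D_p$ act trivially on $\mathcal R_p$.*

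(b) *For a node $q$, let $u_q$ be the discriminant of the two nearby zeros. Then $\mathcal R_q$ has rank two and is pulled back along $u_q$. Its monodromy is a transvection $1+X_q$.*

(c) *Each $\det\mathcal R_p$ is trivial.*

*Proof.* (a) For $a'\in\mathcal U$ near $a$, put $A_p=H^1_c(D_p,\mathcal F_{a'})$ and $B_p=H^1(D_p,\mathcal F_{a'})$. Since $H^0(\mathcal F_a)=0$, the monodromy outside the discs has no invariants or coinvariants. Hence $\bigoplus A_p\to\mathcal R$ is injective and $\mathcal R\to\bigoplus B_p$ is surjective. A local loop acts by the identity plus a sum of variation maps $B_p\to A_p$.

Let $\mathcal R_p$ be the sum of $A_p$ and a lift of a complement to its image in $B_p$, the lift mapping to zero in the other $B_q$. Choose a complement $\mathcal R'$ to $\bigoplus\mathcal R_p$ that maps to zero in every $B_p$. These spaces are stable under monodromy. If $h=\dim H^0(D_p,\mathcal F_{a'})$, then $\dim A_p=k_p-n+h$, and the cokernel of $A_p\to B_p$ has dimension $\dim V^{w_p}-h$. This gives the rank.

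(b) This is the Picard–Lefschetz formula.

(c) The local fundamental group is generated by loops around divisors. At a general point of a divisor, Lemma 1.4 shows that each multiple zero is either a node or has $\rho_p\leq2$ and $\delta_p=0$. In the second case $\mathcal R_p=0$. So these loops act unipotently on $\mathcal R$. ∎

The differentials $du_q$ are independent by Lemma 1.3. At a point of type I with $k_0=2$, let $t^2+bt+a_0$ be the Weierstrass polynomial of $\Delta$ near $0$. For $k_0=1$, write it as $t+a_0$. By Lemma 1.3, these coefficients and the $u_q$ are part of a coordinate system on $\mathcal A$.

## 2. The singular support theorem

### *2A. Perverse sheaves*

We write $SS$ for singular support and $\mu$ for microlocalization. The nearby and vanishing cycle functors $\psi,\phi$ are normalized to preserve perversity. We use the following facts from [KS].

- Proper direct images, noncharacteristic restrictions and tensor products obey the usual bounds on $SS$ (§5.4).
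- Noncharacteristic restriction and microlocalization preserve perversity up to shift (§10.3).
- If $SS(F)$ lies over a submanifold $Y$ near a covector $\xi$, then $F$ is microlocally isomorphic at $\xi$ to a complex on $Y$. This complex is constant if $SS(F)\subseteq T_Y^*$ near $\xi$ (Proposition 6.6.1).

**Lemma 2.1.** *Let $F$ be perverse near $0\in\mathbb C^d$. Let $C$ be the intersection of $T^*_0$ with the union of the components of $SS(F)$ other than $T_0^*$.*

(a) *If $\dim(SS(F)\cap T_0^*)\le\delta$, then the costalk of $F$ at $0$ is in degrees $\ge d-\delta$, and the stalk is in degrees $\le\delta-d$.*

*Now let $F$ be the middle extension of a local system on the complement of a hypersurface.*

(b) *If $C$ has codimension at least two in $T_0^*$, then $T_0^*\not\subseteq SS(F)$.*

(c) *Let $z,\ell$ be independent linear functions with $dz\notin C$. Suppose that $\phi_\ell\psi_zF$ is supported at $0$ and that the monodromy of $\psi_z$ acts trivially on it. Then $T_0^*\not\subseteq SS(F)$.*

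*Proof.* The complex $\mu_0F[d]$ is perverse on $T_0^*$ and supported in $SS(F)$. Moreover $R\Gamma(T_0^*,\mu_0F)$ is the costalk. This and duality give (a).

In (b), $\mu_0F$ is a local system off $C$, and so is constant there. By perversity its sections extend across $C$. They give elements of $H^0$ of the costalk, which is zero because $F$ has no subobject supported at $0$. So $\mu_0F$ vanishes off $C$.

In (c), $\phi_zF$ is supported at $0$, and it is nonzero if $T_0^*\subseteq SS(F)$. Since $F$ has no subobject or quotient on $z=0$, it is the image of $T-1$ on $\psi_zF$, where $T$ is the monodromy. Now apply the exact functor $\phi_\ell$. ∎

Suppose that $\mathcal L$ is a local system on the complement of $\{u_1\cdots u_m=0\}$ and of a divisor defined in the remaining coordinates. Let $T_q$ be its monodromy around $u_q=0$. Iterating the description of $\phi$ just used gives
$$\phi_{u_1}\cdots\phi_{u_m}IC(\mathcal L)=IC\Big(\prod_q(T_q-1)\mathcal L\Big).\tag{2.2}$$
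In the normal crossings case, $T^*_{\{u_1=\cdots=u_m=0\}}$ therefore occurs in $SS(IC(\mathcal L))$ with multiplicity $\operatorname{rank}\prod_q(T_q-1)$.

### *2B. Limits of conormal vectors*

Let $\Lambda\subseteq T^*\widetilde{\mathcal A}$ be the closure of the set of covectors $\sum c_q\,du_q$ at nodal points. It is a conic Lagrangian.

Fix $(a,x)$, and small discs $D_p$ about $0$ and about the multiple zeros. Put $\varpi_0=dt/t$, and $\varpi_p=dt$ for $p\neq 0$. Let $\Phi_p$ be the space of $(\mathbb C^n)^*$-valued principal parts $\varphi_p$ at $p$ for which the $V^*$-valued series $y=\varphi_p\circ df_\gamma$ is bounded. It is the annihilator of $\mathcal V_p^{>-1}$, so it has dimension $\delta_p$. For $\varphi\in\Phi=\bigoplus\Phi_p$, consider the finitely many covectors
$$\xi(\dot a,\dot x)=\sum_p\frac1{2\pi i}\oint_{\partial D_p}\langle\dot a,\varphi_p\rangle\varpi_p-\langle\dot x,y_0\rangle,\qquad (x,y_0)\in W\cdot(\gamma(0),y(0)).\tag{2.3}$$

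**Lemma 2.4.** (a) *The restriction of $\xi$ to $\dot x=0$ determines $\varphi$.*

(b) *Every covector of $\Lambda$ at $(a,x)$ has the form (2.3). If it is a limit of combinations of $du_q$ for nodes $q$ outside $D_p$, then $\varphi_p=0$.*

*In particular, the fibre of $\Lambda$ has dimension at most $\delta(a)$, and $\Lambda$ contains no nonzero conormal vector to $\mathcal N$.*

*Proof.* Part (a) is Lemma 1.3 with $D=[0]$.

For (b), let $q\in D_p$ be a node of a nearby nodal point. Then $du_q$ is proportional to $\dot a\mapsto d\Delta(\dot a)(q)$. It is therefore given by (2.3), with $\varphi_p$ a constant multiple of $d\Delta_{a(q)}/(t-q)$. For $p=0$ we use here that adding a constant to $\varphi_0$ does not change (2.3). The corresponding $y$ is bounded, because $d(\Delta\circ f)$ vanishes on the reflecting hyperplanes.

Now take a convergent sequence of combinations of such covectors. Their functions $\varphi_p$ are polynomials of degree less than $k_p$ divided by the Weierstrass polynomial of $\Delta$. Suppose first that these converge. For every invariant $g\in\mathbb C[V\oplus V^*]^W$, the functions $g(\gamma,y)$ are holomorphic on $D_p$ and converge on its boundary. By the maximum principle they converge throughout $D_p$. Hence the limiting $y$ is bounded, and the condition on $(x,y_0)$ persists.

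If the functions $\varphi_p$ were unbounded, rescaling would give a nonzero limit in $\Phi$ that vanishes on $\dot x=0$. This contradicts (a). So a subsequence converges. ∎

**Lemma 2.5.** *Suppose that $w_p=1$ at the centre of every disc $D_p$. Choose holomorphic lifts $\gamma$ on the discs, with $\gamma(0)=x$.*

(a) *The points to which these lifts deform make up a smooth germ $Y\subseteq\widetilde{\mathcal A}$ of codimension $\delta(a)$, on which $x$ is a submersion. Its general point is nodal with $\delta(a)$ nodes.*

(b) *Let $\xi$ be given by (2.3) with $y_0=y(0)$. If every $(\gamma(p),y(p))$ has trivial stabilizer, then $\Lambda\subseteq T_Y^*$ near $\xi$. This holds for general $\varphi$.*

*Proof.* (a) On the Banach space of bounded holomorphic maps from $D_p$, the differential of $\gamma\mapsto f(\gamma)$ is injective, with cokernel of dimension $\delta_p$. So the map is locally an embedding. Lemma 1.3 gives transversality to $\mathcal A$ and the statement about $x$. The function $\delta$ is constant on $Y$ by (1.2), so Lemma 1.4a applies.

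(b) For nearby covectors of $\Lambda$ at nodal points, the proof of Lemma 2.4 shows that the maps $D_p\to(V\oplus V^*)/W$ are uniformly close to that of $(\gamma,y)$. They stay in the image of the free locus, so they lift holomorphically near $(\gamma,y)$. The base point thus lies on $Y$, and (2.3) vanishes on the tangent space of $Y$ by Cauchy's formula. The last assertion holds because every holomorphic $y$ arises from a meromorphic $\varphi_p$. ∎

### *2C. Reduction to rank two*

**Lemma 2.6.** *Let $q$ be a node of $a$. Let $\mathcal R''$ be a sum of summands in Lemma 1.5 other than $\mathcal R_q$, and put $M''=IC(\sigma^*\bigwedge\mathcal R'')$. If $du_q\notin SS(M'')$ at $(a,x)$, then near that point*
$$IC\big(\sigma^*\textstyle\bigwedge(\mathcal R''\oplus\mathcal R_q)\big)=M''\otimes J_q,$$
*where the sheaf $J_q$ is the ordinary direct image of $\sigma^*\bigwedge\mathcal R_q$ across $u_q=0$. Its singular support lies in $SS(M'')+\mathbb C\,du_q$.*

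*Proof.* The tensor product is noncharacteristic, so it is perverse and obeys this bound. Its restriction to $u_q=0$ lies in perverse degree $-1$, so it has no quotient supported there. Its dual has the same form, so it has no such subobject either. ∎

**Lemma 2.7.** *Let $i\le e$. Every covector in $SS(IC(\bigwedge^i\mathcal R))\subseteq T^*\mathcal A$ annihilates $H^0(E(-D))$ for some effective divisor $D$ of degree $i$.*

*Proof.* On a dense open subset of $H^0(E)\times\operatorname{Sym}^i\mathbb P^1$, take the local system $\bigotimes_{p\in D}\mathcal F_{a,p}$. Its middle extension $\mathcal G$ is pulled back along the surjective map of vector bundles $(a,D)\mapsto(a|_D,D)$. So the proper direct image of $\mathcal G$ to $H^0(E)$ obeys the stated bound.

For general $a$, the cohomology of the fibre is the space of $S_i$-invariants in $H^\bullet(\mathcal F_a)^{\otimes i}$, which is $\bigwedge^i\mathcal R_a$. Hence $IC(\bigwedge^i\mathcal R)$ is a subquotient of a perverse cohomology sheaf of this direct image. ∎

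**Theorem 2.8.** *We have $SS(M)\subseteq\Lambda$. In particular, the stalk of $P[-\dim\mathcal A]$ at $a$ lies in degrees $0,\dots,\delta(a)$.*

*Proof.* The second statement follows from the first by Lemmas 2.1a and 2.4.

Suppose that the first fails. Among the components $T_Z^*$ of $SS(M)$ not contained in $\Lambda$, take one with $\dim Z$ maximal. Let $(a,x)\in Z$ be general. Near this point all other components lie in $\Lambda$. Lemmas 2.1b and 2.4, applied on a normal slice, give $\operatorname{codim}Z\le\delta(a)+1$. By (2.2), $a$ is not nodal. So $\operatorname{codim}Z=\delta(a)+1$, and $a$ has one bad point $p$ as in Lemma 1.4b.

*Type I.* On $\widetilde{\mathcal A}$, the function $\sqrt{a_0}$ is a coordinate. The local system is singular only along the divisors $u_q=0$ and, if $k_0=2$, the divisors $b\pm2\sqrt{a_0}=0$. These cross normally. The last two have the same monodromy, a transvection of $\mathcal R$. On $\bigwedge\mathcal R$ it acts as $1+X$ with $X^2=0$. By (2.2), every component of $SS(M)$ is conormal to a stratum whose general point is nodal. This is a contradiction.

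*Types II and III.* Here $\sigma$ is locally an isomorphism. We first find a functional on $\mathbb C[[t]]^n/t^{k_p}$ that vanishes on $T_aZ$ but not on $t^{\delta_p}\mathbb C[[t]]^n$.

In type II we have $\delta_p=k_p-2$. Take the coefficient of $t^{\delta_p}$ in $d\Delta(\dot a)$.

In type III, $W_p$ is dihedral of order $2m$, with $m\ge2$. Use its invariants $F,G$, of degrees $2,m$, as two of the local coordinates on $V/W$. We may assume that $\Delta$ is a unit times $G^2-F^m$. Since $\bar\gamma$ is general and $w_p\neq1$, the function $F(\gamma)$ has a simple zero, and $2\delta_p<k_p\le2m$. The orders of $F$, $G$ and $G^2-F^m$ at $p$ are constant along $Z$. So a tangent vector with $\dot F=0$ has $\dot p=0$, and it satisfies
$$\operatorname{ord}\dot G\ge\operatorname{ord}G,\qquad \operatorname{ord}(G\dot G)\ge k_p.$$
The variation $\dot F=0$, $\dot G=t^{\delta_p}$ violates the first condition if $\operatorname{ord}G>\delta_p$, and the second otherwise. This is visible modulo $t^{k_p}$, so the functional exists.

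View the functional as a covector $\xi\in T_Z^*$. If $\deg D\le\delta_p$, the image of $H^0(E(-D))$ modulo $t^{k_p}$ contains that of $t^{\delta_p}\mathbb C[[t]]^n$, because $ed_j\ge k_p+\delta_p$. By Lemma 2.7, $\xi\notin SS(IC(\bigwedge^i\mathcal R))$ for $i\le\delta_p$. The same then holds for the local summand $\bigwedge^i\mathcal R_p$. Since $\mathcal R_p$ has rank $2\delta_p$ and trivial determinant, Verdier duality extends this to all $i$.

Thus $SS(IC(\bigwedge\mathcal R_p))$ omits $T_Z^*$, and so lies in $\Lambda$. By (2.2), only nodes in $D_p$ contribute to it. By Lemma 2.4, its fibre at $a$ lies in $\Phi_p$. Now add the nodes of $a$ one at a time, using Lemma 2.6. We find that the fibre of $SS(M)$ lies in $\Phi$. This is impossible, since $\dim\Phi<\operatorname{codim}Z$.

*Type IV.* Pass to a normal slice. The germ $Y$ of Lemma 2.5 becomes a smooth curve, nodal away from the origin, whose conormal space at the origin is $\Phi$. Take this curve as the $z$-axis, and let $\ell$ be a general linear function vanishing on it.

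Since $dz\notin\Phi$, a covector $d\ell+\tau\,dz\in\Lambda$ based near the origin has $\tau$ small. By Lemma 2.5b it is based on $Y$. Hence $\ell$ has just one critical point on each fibre of $z$. It follows that $\phi_\ell\psi_zM$ is supported at the origin, and is the vanishing cycle space of $\ell$ at a nearby point $a'\in Y$. By (2.2), this space is
$$\Big(\prod_qX_q\Big)\textstyle\bigwedge\mathcal R=\varepsilon_1\wedge\cdots\wedge\varepsilon_{\delta(a)}\wedge\bigwedge H^1(\mathbb P^1,\mathcal F_{a'}),$$
where the $\varepsilon_q$ are the vanishing classes of the nodes of $a'$. The identification is canonical once the nodes are ordered, since their monodromies act trivially on this space.

The lifts $\gamma$ vary holomorphically over all of $Y$. They label the nodes in each disc by reflections $s$, so the nodes are not permuted. Each $\varepsilon_q$ is the class of $\alpha_s$ on a circle about $q$, so it is single valued. Finally, $H^1(\mathbb P^1,\mathcal F_{a'})$ is a local system on all of $Y$, because the cover is unramified over the discs. So the monodromy about $z=0$ is trivial, and Lemma 2.1c gives a contradiction. ∎

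## 3. The action of the graded Hecke algebra

Let $\mathbf H$ be the $\mathbb C[\hbar,\kappa]$-algebra generated by $\mathfrak u=V\oplus V^*$ and $\mathbb CW$, subject to $wuw^{-1}=w(u)$ for $u\in\mathfrak u$ and to
$$[v,v']=[\xi,\xi']=0,\qquad[\xi,v]=\hbar\langle v,\xi\rangle-\kappa\sum_s\langle v,\alpha_s^\vee\rangle\langle\alpha_s,\xi\rangle s\tag{3.1}$$
for $v,v'\in V$ and $\xi,\xi'\in V^*$. This is a graded Hecke algebra in the sense of [RS, §1], for $W\subseteq GL(\mathfrak u)$.

The torus $\mathbb T=(\mathbb C^*)^2$ acts on $\mathcal A$ by $((z,c)a)_j(t)=c^{d_j}a_j(t/z)$, and $P$ is equivariant. Write $H_{\mathbb T}^\bullet(\mathrm{pt})=\mathbb C[\hbar,\kappa]$, where $\hbar,\kappa$ correspond to the characters $z,c$. In this section, we build an iterated extension of $P$ whose extension classes satisfy (3.1).

### *3A. A local system*

For $a\in\mathcal U$, let $\Sigma$ be $\mathbb P^1$ minus a small open disc about $0$, and let $*$ be its positive real boundary point. Put $\widehat{\mathcal R}=H^1(\Sigma,*;\mathcal F_a)$.

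Let $c$ be an oriented simple closed curve, and let $v,\xi$ be sections of $\mathcal F_a$ and its dual along $c$. They give a Poincaré dual class $c_v\in\widehat{\mathcal R}$ and a period functional $c^\xi$. If $\mathcal F_a$ is trivial along $c$, the counterclockwise Dehn twist acts by
$$\tau_c=1+\sum_j c_{v_j}\otimes c^{\xi_j},$$
where $v_j,\xi_j$ are dual bases. This formula fixes our sign for $c_v$.

Let $\partial$ be a curve parallel to the boundary. A choice of $x$ identifies $\mathcal F_{a,0}$ with $V$, and
$$\mathcal R=\Big(\bigcap_\xi\ker\partial^\xi\Big)\Big/\{\partial_v\mid v\in V\}.$$
Let $v\in V$ act by exterior multiplication by $\partial_v$, and let $\xi\in V^*$ act by contraction with $\partial^\xi$. These operators anticommute. They make $\mathcal L_0=\sigma_*\sigma^*\bigwedge\widehat{\mathcal R}$ a $W$-equivariant local system of free $\bigwedge\mathfrak u$-modules. Applying $\xi_1\cdots\xi_n$ identifies $\mathcal L_0/\mathfrak u\mathcal L_0$ with $\sigma_*\sigma^*\bigwedge\mathcal R$, and twists the $W$-action by $\det$.

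Put $\omega_s=\frac12\alpha_s\wedge\alpha_s^\vee\in\bigwedge^2\mathfrak u$, and consider the form of Knizhnik–Zamolodchikov type
$$\Theta=\frac1{\pi i}\sum_s d\log\langle x,\alpha_s^\vee\rangle\;\omega_s\,s.$$
It is closed and commutes with $W$. It commutes with $\mathfrak u$ because $\omega_s\wedge(su-u)=0$; this is the identity [RS, (1.7)]. On $\mathcal L_0/\mathfrak u^3\mathcal L_0$ we have $\Theta\wedge\Theta=0$. So adding $\Theta$ to the connection defines a new local system $\mathcal L$. Its subquotients $\mathcal L/\mathfrak u^2\mathcal L$ and $\mathfrak u\mathcal L$ are unchanged.

The loop in $z$ acts on $\widehat{\mathcal R}$ by $\tau_\partial^{-1}$ and fixes $x$. The loop in $c$ acts trivially on $\widehat{\mathcal R}$ and rotates $x$ once. The logarithms of their monodromies on $\mathcal L$ are therefore
$$L_z=-\sum_jv_j\wedge\xi_j,\qquad L_c=-\sum_s(\alpha_s\wedge\alpha_s^\vee)\,s.\tag{3.2}$$

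**Lemma 3.3.** *Near a point of type I, let $T_0$ be the monodromy of $\mathcal L$ when a nearby zero circles $0$.*

(a) *On its generalized $1$-eigenspace, $T_0$ is the identity.*

(b) *If $k_0=2$ and $T_1$ is the monodromy of the half twist of the two zeros, then*
$$(1-T_1)(1+T_0T_1)(1-T_0)=0=(1-T_0)(1+T_1T_0)(1-T_1).$$

*Proof.* Locally $\mathcal L$ is a sum over pairs of nearby sheets $\{x,sx\}$. Fix a pair, and write $\alpha=\alpha_s$ and $\omega=\omega_s$. The operator $s$ exchanges the two sheets. On $D_0$, the sheaf $\mathcal F$ is the sum of a constant sheaf and a rank one part spanned by $\alpha$.

Let $\widehat T$ be the monodromy of $\bigwedge\widehat{\mathcal R}$ along the first loop. It comes from $\tau_c\tau_\partial^{-1}$, where $c$ encloses $0$ and one zero. This mapping class has no effect on the constant part. The rank one part has no cohomology along $c$, so $\tau_c^2$ has no effect on it. Hence $\widehat T^2=1-2\omega$.

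The loop changes the signs of $\partial_\alpha$ and $\partial^{\alpha^\vee}$. It acts trivially on $\ker\partial^{\alpha^\vee}/\mathbb C\partial_\alpha$, because the rank one part has no cohomology on a disc with one branch point. Hence $\widehat T\omega=\omega\widehat T=-\omega$.

Up to an exact form, $\Theta=\frac1{2\pi i}\omega s\,d\log a_0$. Therefore $T_0=s\widehat T(1-\omega s)=s\widehat T+\omega$. It follows that
$$T_0\omega=\omega T_0=-s\omega,\qquad 1-T_0^2=2\omega(1+s).$$
Thus $(T_0-1)(T_0+1-2\omega)=0$, which proves (a).

For (b), let $c$ now enclose the two zeros but not $0$. Write $c_\alpha$ and $c^{\alpha^\vee}$ also for the corresponding exterior multiplication and contraction. By Picard–Lefschetz, $T_1=1+X$ with $X=\frac14c_\alpha c^{\alpha^\vee}$. The operator $X'=\widehat T^{-1}X\widehat T$ has the same form, for a curve $c'$ passing on the other side of $0$.

The boundary of $D_0$ is homologous to $c+\partial$ and to $c'+\partial$. The two resulting trivializations of the rank one part along $\partial$ differ by a sign. So $c'_\alpha=c_\alpha\pm2\partial_\alpha$, and the functionals satisfy the same relation with the same sign. All four operators attached to $c$ and $\partial$ anticommute, so $X'X=2\omega X$. Hence $XT_0X=-2s\omega X$, and
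$$X(1+T_0+T_0X)(1-T_0)=2\omega X(1+s)-2s\omega X(1+s)=0.$$
In the same way, $(1-T_0)(1+T_0+XT_0)X=0$. ∎

### *3B. Extension across the discriminant*

**Proposition 3.4.** *The perverse sheaf $Q=IC(\mathcal L)$ on $\mathcal A$ has no composition factor supported outside $\mathcal U$. It therefore has a filtration with quotients $P$, $\mathfrak u\otimes P$ and $\bigwedge^2\mathfrak u\otimes P$.*

*Proof.* Let $Z$ be a maximal support of such a factor, and let $a\in Z$ be general. Near $a$, the characteristic cycle of $Q$ then strictly exceeds that of $IC(\operatorname{gr}\mathcal L)$.

Suppose that $r(Z)\ge2$. Work near $a$, and let $i,j$ be the inclusions of $Z$ and its complement. By Theorem 2.8 and Lemma 2.1a, $i^!P$ lies in perverse degrees $\ge2$. So ${}^pj_*j^*P=P$. Now $j^*Q$ is filtered by copies of $j^*P$, the functor ${}^pj_*$ is left exact, and $Q\subseteq{}^pj_*j^*Q$. So the characteristic cycle has no excess.

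Suppose that $\Delta(a)(0)\ne0$. The proof of Lemma 1.5 applies to $\widehat{\mathcal R}$, with the lifts chosen in $\bigcap\ker\partial^\xi$. It splits the filtration of $\widehat{\mathcal R}$ near $a$. Also $\Theta$ is exact near $a$. So $\mathcal L\cong\operatorname{gr}\mathcal L$ there, and again there is no excess.

By Lemma 1.4, only type I remains. Apply (2.2) to the nodes and pass to a normal slice. We obtain a local subsystem $\mathcal L'\subseteq\mathcal L$ on the $a_0$-line or the $(b,a_0)$-plane, such that $IC(\mathcal L')$ has a composition factor at the origin. On the line, this contradicts Lemma 3.3a.

On the plane, use Lemma 2.1c with $z=b$ and $\ell=a_0$. A line $b=\epsilon$ meets the singular locus $a_0(b^2-4a_0)=0$ in two points. The space $\phi_{a_0}\psi_bIC(\mathcal L')$ is the cohomology of this line relative to a distant base point. It is the space of crossed homomorphisms $\beta$ from the free group $\langle g_0,g_1\rangle$ to the fibre of $\mathcal L'$, with $\beta(g_j)\in\operatorname{im}(1-T_j)$.

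The monodromy about $b=0$ acts through an automorphism of the free group. This automorphism induces the identity on the fundamental group of the complement in the plane, which is $\langle g_0,g_1\mid(g_0g_1)^2=(g_1g_0)^2\rangle$. We have
$$\beta((g_0g_1)^2)-\beta((g_1g_0)^2)=(1-T_1)(1+T_0T_1)\beta(g_0)-(1-T_0)(1+T_1T_0)\beta(g_1),$$
and this is zero by Lemma 3.3b. So every $\beta$ descends to that group, and the monodromy is trivial. Hence $T_0^*\not\subseteq SS(IC(\mathcal L'))$, a contradiction. ∎

**Theorem 3.5.** *The action of $W$ on $P$ extends to a homomorphism of $\mathbb C[\hbar,\kappa]$-algebras*
$$\mathbf H\longrightarrow\operatorname{Ext}^\bullet_{\mathbb T}(P,P).$$
*It sends $V$ into $\bigoplus_i\operatorname{Ext}^1_{\mathbb T}(P_i,P_{i+1})$ and $V^*$ into $\bigoplus_i\operatorname{Ext}^1_{\mathbb T}(P_i,P_{i-1})$.*

*Proof.* Write the filtration as $Q\supseteq Q_1\supseteq Q_2$. By Proposition 3.4, $Q/Q_2$ and $Q_1$ are middle extensions. By (3.2), their local systems have trivial monodromy along $\mathbb T$, so both are equivariant. Write the extension class of $Q/Q_2$ as
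$$\sum_j\big(v_j\otimes\theta(\xi_j)+\xi_j\otimes\theta(v_j)\big)\in\mathfrak u\otimes\operatorname{Ext}^1_{\mathbb T}(P,P),$$
and abbreviate it to $\sum u_j\otimes\theta_j$. The map $\theta$ is $W$-equivariant and has the stated degrees.

Multiplication by $u\in\mathfrak u$ is a morphism $Q/Q_2\to Q_1$. These morphisms determine the extension class of $Q_1$. The Yoneda product of the two classes is thus
$$\sum_{j,k}u_j\wedge u_k\otimes\theta_k\theta_j\in\operatorname{Ext}^2_{\mathbb T}(P,Q_2).$$

We compute this product in a second way. Represent $R\operatorname{Hom}_{\mathbb T}(P,-)$ on $Q_2\to Q_1\to Q_1/Q_2$ by a short exact sequence of differential graded $\mathbb C[\hbar,\kappa]$-modules in nonnegative degrees. Their Koszul complexes, obtained by tensoring with $H^\bullet(\mathbb T)$, compute the nonequivariant Ext groups [GKM1].

The class of $Q$ in $\operatorname{Ext}^1(P,Q_1)$ is represented by a cochain $\eta$ of degree one together with two components along $H^1(\mathbb T)$. These components are the monodromy logarithms $L_z,L_c\colon P\to Q_2$. The cocycle condition reads $d\eta=\pm(\hbar L_z+\kappa L_c)$. The image of $\eta$ modulo $Q_2$ represents $Q/Q_2$, because equivariant $\operatorname{Ext}^1$ injects into ordinary $\operatorname{Ext}^1$. The Yoneda product is the image of this class under the connecting homomorphism, namely $d\eta$.

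Now insert (3.2), recalling that the twist by $\det$ replaces $s$ by $-s$. We get
$$\sum_{j,k}u_j\wedge u_k\otimes\theta_k\theta_j=\pm\Big(\hbar\sum_jv_j\wedge\xi_j-\kappa\sum_s(\alpha_s\wedge\alpha_s^\vee)\otimes s\Big).$$
Comparing coefficients gives (3.1), after changing the sign of $\theta$ on $V^*$ if necessary. ∎

## 4. The Springer correspondence

In this section, we decompose the restriction $S_i=M_i|_{\mathcal N}[-n]$. Since $W$ fixes $\mathcal N$ pointwise, it acts on $S_i$.

Let $w\in W$, and let $V_\theta$ be its eigenspace for $\exp(2\pi i\theta)$, where $0<\theta\le1$. Consider series $\gamma$ of positive order with monodromy $w$. The order of $\Delta(f(\gamma))$ is smallest when $\bar\gamma$ is general, and then (1.2) equals
$$\delta_w=\sum_s\min\{\theta\mid\alpha_s^\vee|_{V_\theta}\ne0\}-\sum_\theta(1-\theta)\dim V_\theta.\tag{4.1}$$

Let $\mathcal N_w$ be the closure of the set of $a\in\mathcal N$ that equal $f(\gamma)$ at $0$ for a series attaining this minimum. Since $\det df_\gamma$ then has order at most $N$, Hensel's lemma shows that this condition depends only on $a$ modulo $t^{2N+2}$. The allowed jets form an irreducible set, and $H^0(E)$ surjects onto the space of jets. So $\mathcal N_w$ is irreducible. For example, $\mathcal N_1$ is defined by the conditions $t^{d_j}\mid a_j$, and has codimension $N$ in $\mathcal N$.

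**Theorem 4.2.** *Let $W$ be an irreducible locally real reflection group.*

(a) *Each $S_i$ is a semisimple perverse sheaf.*

(b) *Each simple summand of $S_i$ has support $\mathcal N_w$ for some conjugacy class $w$, and this support has codimension $\delta_w$ in $\mathcal N$.*

(c) *For each irreducible representation $\chi$ of $W$, exactly one simple summand $IC(\mathcal N_{w_\chi},\mathcal L_\chi)$ of $\operatorname{Hom}_W(\chi,S_N)$ has $T^*_{\mathcal N_1}\mathcal N$ in its singular support. The map*
$$\chi\longmapsto(w_\chi,\mathcal L_\chi)$$
*is injective. Thus the sum of all simple summands of $S_N$ with this property is*
$$\mathrm{Spr}=\bigoplus_\chi\chi\otimes IC(\mathcal N_{w_\chi},\mathcal L_\chi),\qquad\text{and}\qquad\operatorname{End}(\mathrm{Spr})=\mathbb CW.$$

(d) *We have $w_\chi=1$ if and only if $\chi=\det$.*

In particular, $\chi$ occurs in the stalk of $P$ at a general point of $\mathcal N_{w_\chi}$, in the top degree permitted by Theorem 2.8.

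*Proof.* (a) By Theorem 2.8 and Lemma 2.4, the inclusion $\iota\colon\mathcal N\to\widetilde{\mathcal A}$ is noncharacteristic for $M_i$. So $S_i$ is perverse, and $\iota^!M_i=\iota^*M_i[-2n](-n)$.

The local system $\mathcal R$ is a summand of a sum of copies of the first cohomology of the smooth compactified cameral covers. Hence $M_i$ is a summand of a complexified pure Hodge module. The functor $\iota^*$ does not raise weights and $\iota^!$ does not lower them. So $S_i$ is pure, and therefore semisimple [Sa].

(b) Let $Z$ be the support of a simple summand, with general point $a$. Then $T_Z^*\mathcal N$ lies in the image of $\Lambda$, so $\operatorname{codim}_{\mathcal N}Z\le\delta(a)$. By Lemma 1.4c, equality holds, $\bar\gamma$ is general at $0$, and the other multiple zeros are nodes. The summand contributes to the stalk of $M[-\dim\mathcal A]$ in degree $\delta(a)$.

Suppose that $a$ has a node $q$. Let $\mathcal R''$ be the sum of all local summands except $\mathcal R_q$, and define $M''$ as in Lemma 2.6. By Theorem 2.8, (2.2) and Lemma 2.4, the fibre of $SS(M'')$ omits $du_q$ and has dimension at most $\delta(a)-1$. So $M=M''\otimes J_q$. By Lemma 2.1a, its shifted stalk vanishes in degree $\delta(a)$, a contradiction.

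Thus $Z\subseteq\mathcal N_w$ for $w=w_0$, and $Z$ has codimension $\delta_w$. By Lemma 1.4c, $\mathcal N_w$ has codimension at least $\delta_w$. Hence $Z=\mathcal N_w$.

(c) A general $a\in\mathcal N_1$ has no multiple zero except $0$. There it has $|W|$ holomorphic lifts $\gamma=tv+\cdots$, with $v$ regular. The conormal space to $\mathcal N_1$ in $\mathcal N$ is $\Phi_0$. Let $\Omega\subseteq T^*_{\mathcal N_1}\mathcal N$ be the dense open set of pairs $(a,\varphi)$, with $a$ general, for which $y(0)$ is regular.

Over a point of $\Omega$, formula (2.3) gives $|W|$ covectors, one for each lift $\gamma$. They form a principal $W$-cover $\widetilde\Omega\to\Omega$. This cover is pulled back from $V_{\rm reg}\to V_{\rm reg}/W$ along $a\mapsto((t^{-d_j}a_j)(0))_j$. That map is linear and surjective, so $\widetilde\Omega$ is connected.

By Lemma 2.5, $M_N$ is microlocally a constant sheaf on a germ $Y$ at each point of $\widetilde\Omega$. A general point of $Y$ has $N$ nodes, and $\prod_qX_q$ has rank one on $\bigwedge^N\mathcal R$. So this constant sheaf has rank one. Hence $\mu_{\mathcal N_1}(M_N)$ is, over $\Omega$ and up to shift, a $W$-equivariant rank one local system on $\widetilde\Omega$.

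Since $\iota$ is noncharacteristic, $\mu_{\mathcal N_1}(S_N)$ is, up to shift, the direct image of $\mu_{\mathcal N_1}(M_N)$ along $T^*_{\mathcal N_1}\widetilde{\mathcal A}\to T^*_{\mathcal N_1}\mathcal N$ [KS, Theorem 6.7.1]. On $\Omega$ it is therefore the regular local system of a connected $W$-cover, tensored with a rank one local system. Its multiplicity spaces for the various $\chi$ are irreducible and pairwise nonisomorphic. Together with (a) and (b), this proves (c).

(d) Fix a general $a\in\mathcal N_1$ and a lift $\gamma$. Let $\mu$ be the restriction of $\mu_{\mathcal N_1}(S_N)$ to $\Phi_0$, shifted to begin in degree zero. As in Lemma 2.1, $H^0(\Phi_0,\mu)$ is the stalk of the part of $S_N$ supported on $\mathcal N_1$. It consists of the sections over $\Omega\cap\Phi_0$ that extend across a general point of each hyperplane $sy(0)=y(0)$.

A generator on the sheet $y_0=y(0)$ identifies the fibre of $\mu$ with $\mathbb CW$, and the monodromy in $\Omega\cap\Phi_0$ is scalar. We claim that the germs extending across the hyperplane of $s$ form the subspace $\mathbb CW(1-s)$. Granting this, the monodromy is trivial, and
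$$H^0(\Phi_0,\mu)=\bigcap_s\mathbb CW(1-s)\cong\det.$$
This proves (d).

To prove the claim, take $\varphi$ general on that hyperplane. The covectors above it form one $W$-orbit, and the covector $\xi$ with $y_0=y(0)$ has stabilizer $\langle s\rangle$. So near $\varphi$, the complex $\mu$ is induced from the contribution of $\xi$. We compute this contribution by first restricting $M_N$ to $\{x\in V^s\}$, where it splits into eigensheaves $M^+\oplus M^-$ for $s$.

Repeat the proof of Lemma 2.5 with lifts to $V/\langle s\rangle=V^s\times\mathbb C$. Over $\{x\in V^s\}$, these lifts form a smooth germ $Y'$, and their last coordinate has Weierstrass polynomial $t^2+bt$. The smooth divisor $Y''=\{b=0\}$ meets $\mathcal N$ transversally in $\mathcal N_1$. Near the image of $\xi$, we get $SS(M^\pm)\subseteq T^*_{Y'}\cup T^*_{Y''}$. So $M^\pm$ is microlocally a complex on $Y'$ that is locally constant on $Y''$ and on its complement. It can therefore be identified at a general point of $Y''$. Such a point is of type I, with $k_0=2$ and $N-1$ nodes.

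Apply (2.2) to these nodes. Apart from constant summands, what remains is $IC(\mathcal R_0)$ on the plane with singular lines $b=\pm2\sqrt{a_0}$. Both monodromies are the transvection $1+X$. Its stalk at the origin is computed by the complex
$$\mathcal R_0\xrightarrow{\,(X,X)\,}\operatorname{im}X\oplus\operatorname{im}X,$$
and $s$ exchanges the last two summands. So on the line $\sqrt{a_0}=0$, the invariant part is $IC(\mathcal R_0)$, and the anti-invariant part is a rank one skyscraper at $b=0$. The skyscraper has constant microlocalization. The invariant part has no subobject at $b=0$, so its microlocalization has no section extending across the hyperplane. This proves the claim. ∎

## 5. Examples

### *5A. The strata in types $A_1$ and $H_3$*

For $W=\{1,s\}$, we have $\mathcal N_s=\mathcal N$, and $\mathcal N_1$ is a divisor. The trivial representation corresponds to $\mathcal N_s$ and the sign representation to $\mathcal N_1$. This matches the regular and zero orbits of $\mathfrak{sl}_2$.

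For $H_3$, formula (4.1) gives the following values. A class is recorded by the exponents $\theta$ of its eigenvalues.

| exponents | $\delta_w$ | exponents | $\delta_w$ |
|---|---|---|---|
| $\frac1{10},\frac12,\frac9{10}$ | 0 | $\frac25,\frac35,1$ | 5 |
| $\frac16,\frac12,\frac56$ | 1 | $\frac12,\frac12,\frac12$ | 6 |
| $\frac15,\frac45,1$ | 2 | $\frac12,\frac12,1$ | 7 |
| $\frac3{10},\frac12,\frac7{10}$ | 3 | $\frac12,1,1$ | 8 |
| $\frac13,\frac23,1$ | 4 | $1,1,1$ | 15 |

**Table 1.** The numbers $\delta_w$ for $H_3$.

### *5B. Homogeneous curves*

Suppose that $V^w=0$ and that $w$ has a regular eigenvector $v$ with eigenvalue $\exp(2\pi i\nu)$, where $0<\nu<e$. Then $a=f(t^\nu v)$ lies in $\mathcal A$. It is fixed by a one-dimensional subtorus $\mathbb T_\nu\subseteq\mathbb T$, on which $\kappa=\nu\hbar$. Let $\mathbf H_\nu$ be the specialization of $\mathbf H$ at $\hbar=1$ and $\kappa=\nu$. Let $L_\nu$ be the simple quotient of its polynomial representation $S(V)$.

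**Corollary 5.1.** *The specialized equivariant stalk $H^\bullet_{\mathbb T_\nu}(\{a\},P)/(\hbar-1)$ is a finite dimensional $\mathbf H_\nu$-module, and $L_\nu$ is one of its composition factors.*

*Proof.* The equivariant stalk is finitely generated over $\mathbb C[\hbar]$, and Theorem 3.5 gives the action. The summand $P_0$ contributes a line that is fixed by $W$ and killed by $V^*$. This line generates a nonzero quotient of $S(V)$. ∎

The finite dimensionality of $L_\nu$ was known by algebraic methods [Et, GJ]. The geometric realization extends that of [OY] beyond Weyl groups.

### *5C. The group $G(4,2,2)$*

This group is generated by reflections of order two, so the sheaves (1.1) are defined, but it is not locally real. Its discriminant consists of three lines through the origin of $\mathbb C^2$. The curves passing through the origin form a divisor in $\mathcal A$.

At a general point of this divisor, $\gamma=t^{1/4}v+\cdots$, so $k_p=3$ and $\delta_p=0$. The summand $\mathcal R_p$ has rank one. A loop around the divisor is a full twist of the three zeros, and acts on $\mathcal R_p$ by the scalar $w_p^{\pm1}=\pm i$. So $SS(M_1)$ has a nonzero fibre at a point with $\delta(a)=0$, and the conclusion of Theorem 2.8 fails. We do not know whether the theory extends to groups with reflections of higher order, such as $G(r,1,n)$ and $G_4$.
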